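\documentclass[a4paper,oneside,10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\itr}{\operatorname{int}}
\newcommand{\Arm}{\operatorname{Arm}}

\begin{document}

\title{A weak defect line orders the critical planar four-state Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We modify the edge-weight of the critical planar random-cluster model with $q=4$ along a single line. Combining the Baxter--Kelland--Wu coupling and the Gaussian Free Field limit with a Pfaffian computation, we prove that any increase creates an infinite cluster, and that any decrease asymptotically disconnects the two half-planes.
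\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
What happens to a critical planar model when its couplings are changed along one line? Scaling theory predicts that the answer depends on the dimension $x$ of the energy operator, see \cite{IPT}. If $x>1$, a weak defect should be invisible at large scales. If $x<1$, a defect of any strength should grow under renormalisation until it separates the plane into two halves. Read in imaginary time, this is the prediction of Kane and Fisher \cite{KF} for an impurity in a Luttinger liquid, and of Eggert and Affleck \cite{EA} for the Heisenberg chain. For the $q$-state Potts model, it says that a line of stronger bonds orders the critical model when $2<q\le4$.

The rigorous results that we know of concern other regimes. For critical Bernoulli percolation, Zhang \cite{Zha} proved that a line with parameter $p<1$ never produces an infinite cluster. The Ising model is marginal, and its exact solution shows that the defect changes local exponents without creating order \cite{Bar,MP}. Below criticality, the effect of a defect line on the correlation length was determined by Friedli, Ioffe and Velenik \cite{FIV} and by Ott and Velenik \cite{OV}. To our knowledge, the prediction for a weak defect in a critical model with $x<1$ has remained unproved.

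The homogeneous model is now well understood. Starting from the convergence of the six-vertex height function to the Gaussian Free Field (GFF) \cite{DKLM}, Chen, Duminil-Copin, He, Jacopin, Krachun, Manolescu and Xia \cite{CDH} computed the critical exponents for $q=4$. In particular, their result gives $x=1/2$. Convergence of the loops to conformal loop ensembles was then obtained in \cite{ADHLM} for $q=4$ and in \cite{OAI} for $1\le q\le4$. Exponents indicate that a weak defect grows. They do not exclude that it stops growing at an intermediate, scale-invariant defect like that of the Ising model. This is the main difficulty.

We resolve it for $q=4$ using the central tool of \cite{CDH}, the \emph{M-formula}, which evaluates products of cosines over loops in terms of the GFF. In \cite{CDH}, the formula is applied to two or four charges in order to compute probabilities. Here we place a diverging number of charges on a segment and use their generating function as the \emph{density of a new measure}. This measure is stochastically dominated by the model with a defect, and it can be solved exactly. The solvability reflects the fact, known in physics, that the boundary sine-Gordon model with $x=1/2$ is a theory of free fermions \cite{Gui,KF,AKL}.

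\subsection{Main results for the random-cluster model}
For a finite subgraph $G$ of $\Z^2$, edge-weights $(p_e)$ and boundary condition $\xi$, the random-cluster measure with $q=4$ gives to a configuration $\omega$ a probability proportional to
\[
4^{k(\omega^\xi)}\prod_e p_e^{\omega_e}(1-p_e)^{1-\omega_e},
\]
where $k(\omega^\xi)$ is the number of clusters after the wirings of $\xi$ are added. The homogeneous model is critical at $p_c=2/3$.

Fix an edge $e_0$ incident to the origin, horizontal or vertical. The \emph{defect} is the set of its translates by $\Z\times\{0\}$. Give weight $p$ to the edges of the defect and weight $p_c$ to all other edges. Write $\mu^\xi_{G,p}$ for the resulting measure, and $\mu_p$ for its infinite-volume limit with free boundary conditions. This is the smallest of the infinite-volume limits. It has no infinite cluster for $p\le p_c$, by \cite{DST}.

\begin{theorem}\label{thm:perco}
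For every $p>p_c$, we have $\mu_p[0\leftrightarrow\infty]>0$. Moreover,
\[
\mu_p[0\leftrightarrow\infty]\ge(p-p_c)^{1/4+o(1)}\qquad\text{as }p\searrow p_c .
\]
\end{theorem}

The next theorem quantifies how the defect separates the two half-planes. Let $\La_R=[-R,R]^2$.

\begin{theorem}\label{thm:cut}
Let $\eta>0$. For every $p>p_c$, there exists $C$ such that for all $R\ge1$,
\[
\mu_p[\La_R\text{ is crossed from top to bottom by a dual path}]\le CR^{-1+\eta}.
\]
For every $p<p_c$, the same bound holds for open paths.
\end{theorem}

At $p=p_c$, both probabilities are bounded away from $0$. The exponents $1/4$ and $1$ are those given by scaling theory. We prove only the inequalities stated, not the reverse ones. We treat neither $q=3$ nor the quantum chain itself.

\subsection{Main result for the four-state Potts model}
Consider the four-state Potts model on $\Z^2$ with coupling $\beta$ on the defect and critical coupling $\beta_c=\log3$ elsewhere. Let $\mathbb P^1_\beta$ be the infinite-volume limit with boundary colour $1$. By the Edwards--Sokal coupling \cite{Gri}, $\mathbb P^1_\beta[\sigma_0=1]-\frac14\ge\frac34\mu_p[0\leftrightarrow\infty]$ for $p=1-e^{-\beta}$. This gives the following.

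\begin{corollary}
For every $\beta>\beta_c$, the model has at least four distinct Gibbs measures. Moreover, $\mathbb P^1_\beta[\sigma_0=1]-\frac14\ge(\beta-\beta_c)^{1/4+o(1)}$ as $\beta\searrow\beta_c$.
\end{corollary}

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the results on the homogeneous model that we use. In Section~\ref{sec:amplify}, we show that beyond the scale $(p-p_c)^{-2+o(1)}$, the defect dominates a fixed density of fully open boxes. Section~\ref{sec:tilt} constructs the solvable measure and shows that it pins the height function to an even constant. In Section~\ref{sec:arms}, we deduce that dual clusters avoid the line. Section~\ref{sec:proof} concludes by a renormalisation argument.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Write $\phi$ for the critical measure on $\Z^2$, $\phi_\delta$ for its copy on $\delta\Z^2$, and $\phi^\xi_G$ for the critical measure on $G$. Boundary conditions $0$ and $1$ are free and wired. Set $\La_r(x)=x+\La_r$ and $\Ann(r,R)=\La_R\setminus\La_r$. We identify $x\in\mathbb R$ with $(x,0)$, and round lengths to the lattice. A set is \emph{open} in $\omega$ if all its edges are.

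We use the FKG inequality, the domain Markov property, and monotonicity in the weights and in the boundary conditions without comment \cite{Gri}. Unless stated otherwise, $p=p_c+\eps$ with $\eps>0$ and $\mu=\mu_p$. Constants $c,C$ do not depend on $\eps$.

\subsection{Qualitative properties}
The RSW estimate \cite{DST} states that under the critical measure, a rectangle is crossed in a given direction, by an open or a dual path, with probability at least $c$. This holds for all boundary conditions at a macroscopic distance from the rectangle, and $c$ depends only on the shape. For open paths, the bound extends to $\mu$ by monotonicity. For dual paths, it extends to rectangles away from the defect.

We also use the mixing property \cite{DM}. For an event depending on $\La_r$, the probabilities $\phi^\xi_{\La_{2r}}$ for different $\xi$ agree up to a constant factor. If $A$ depends on $\La_r$ and $B$ on the outside of $\La_R$, with $R\ge 2r$, then $|\phi[A\cap B]-\phi[A]\phi[B]|\le C(r/R)^c$.

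The next lemma needs only open circuits, so it remains valid in the presence of the defect.

\begin{lemma}\label{lem:barrier}
Let $Q$ be a rectangle, $Q^+$ its $\rho$-neighbourhood, and $D$ a decreasing event depending on $Q$. Then $\mu^0_{Q^+,p}[D]\le C\mu^1_{Q^+,p}[D]$, where $C$ depends only on an upper bound for $\operatorname{diam}(Q)/\rho$.
\end{lemma}

\begin{proof}
Given the configuration in $Q$, an open circuit surrounds $Q$ in $Q^+$ with probability at least $c$. Given the outermost such circuit, $D$ has probability at most $\mu^1_{Q^+,p}[D]$.
\end{proof}

\subsection{Loop representation and the M-formula}
The interfaces between primal and dual clusters form a family of loops. Give each loop $\ell$ an independent uniform sign $\xi_\ell$. The height function $h$ increases by $\xi_\ell$ when one enters $\itr(\ell)$. It is even on primal vertices and odd on dual ones, and is defined up to an additive constant in $2\Z$. This is the Baxter--Kelland--Wu coupling \cite{BKW}.

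Set $h(f)=\int hf$. The variable $e^{i\pi h(f)}$ is well defined when $\int f\in\Z$. Put
\[
\cE(f)=-\iint f(x)f(y)\log|x-y|\,dx\,dy .
\]

\begin{proposition}[M-formula]\label{prop:M}
Let $f$ be a linear combination of smooth compactly supported functions and indicators of discs, with $\int f\in\Z$. Then
\[
\lim_{n\to\infty}\phi_{1/n}\big[e^{i\pi h(f)}\big]=e^{-\cE(f)/2}\,\mathbf 1_{\{\int f=0\}} .
\]
\end{proposition}

\begin{proof}
For $\int f=0$, this is \cite[Theorem 3.1]{CDH}. For $\int f=k\ne0$, we use the doubling argument of \cite[Section 5]{CDH}. The expectation $b_n$ on the left is real by symmetry. Let $f_R$ be the translate of $f$ by an integer $R$.

The conditional expectation of $e^{i\pi h(f)}$ given $\omega$ is determined by the loops meeting a fixed disc. By RSW, these loops stay in $\La_{\sqrt R}$ with probability $1-o_R(1)$, uniformly in $n$. Mixing then gives $b_n^2=\phi_{1/n}[e^{i\pi h(f-f_R)}]+o_R(1)$. As $n\to\infty$, the last expectation tends to $e^{-\cE(f-f_R)/2}=O(R^{-k^2})$.
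\end{proof}

The limit equals $\E[e^{i\Phi(f)}]$, where $\Phi$ is the full-plane GFF with covariance $-\log|x-y|$ and an additive constant uniform modulo $2\pi$.

\subsection{Estimates at criticality}
Let $H_r(x)$ be the event that $\La_r(x)$ has a horizontal open crossing. For $r=1$, we let it denote instead the event that $e_0+x$ is open. The mixing rate is $\Delta(r,R)=\phi^1_{\La_R}[H_r(0)]-\phi^0_{\La_R}[H_r(0)]$. By \cite[Theorem 1.2]{CDH} and its scale-to-scale form (Lemma 2.7 and Section 6 there), as $R\to\infty$ and $R/r\to\infty$ respectively,
\begin{equation}\label{eq:exponents}
\phi[0\leftrightarrow\partial\La_R]=R^{-1/8+o(1)},\qquad \Delta(r,R)=(r/R)^{1/2+o(1)} .
\end{equation}

Let $A_R$ be the event that an open circuit in $\Ann(R,2R)$ surrounds $\La_R$. We use the following form of the coupling results of Duminil-Copin and Manolescu \cite[Section 4]{DM}.

\begin{proposition}[\cite{DM}]\label{prop:boost}
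There exists $c>0$ such that for all $\La_r(x)\subset\La_R$ and all boundary conditions $\xi\le\xi'$ on $\La=\La_{8R}$,
\[
\phi^{\xi'}_\La[H_r(x)]-\phi^\xi_\La[H_r(x)]\ge c\,\Delta(r,R)\big(\phi^{\xi'}_\La[A_R]-\phi^\xi_\La[A_R]\big).
\]
\end{proposition}

In the terminology of \cite{DM}, this combines two statements. First, the two measures can be coupled so as to induce a boosting pair of boundary conditions on a well-separated flower domain at scale $R$, with probability at least a constant times that of a disagreement at this scale. Second, such a pair changes the probability of $H_r(x)$ by at least $c\Delta(r,R)$.

Finally, we need a four-arm bound, for which any exponent larger than $1$ would do. It rests on two results. By \cite{ADHLM} and duality, the outermost loops in a wired disc converge to $\mathrm{CLE}_4$. By Gao, Nolin and Qian \cite{GNQ}, the loops of $\mathrm{CLE}_4$ in the unit disc make four crossings of a centred annulus with radii $s$ and $s'\le1/2$ with probability at most $C(s')s^2$.

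\begin{lemma}\label{lem:four}
Let $F_{s,R}$ be the event that the loops make four crossings from $\La_{sR}$ to $\partial\La_R$. Then $\limsup_{R\to\infty}\max_\xi\phi^\xi_{\La_R}[F_{s,R}]\le Cs^2$.
\end{lemma}

\begin{proof}
The event produces four alternating arms from $\La_{sR}$ to $\partial\La_{R/2}$. By mixing, it suffices to bound the probability of these arms in the wired disc of radius $R$. They imply that two distinct clusters of $\Ann(sR,R/8)$ cross this annulus and are both connected to $\partial\La_{R/2}$.

Given the configuration in $\La_{R/8}$, this last event is increasing. By FKG and RSW, it costs only a constant factor to require in addition an open circuit in $\Ann(R/4,R/2)$ connected to the wired boundary. The four interfaces bordering the two clusters then belong to outermost loops. The two results quoted above conclude the proof.
\end{proof}

\section{Amplifying the defect}\label{sec:amplify}

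For a finite set $X\subset16r\Z$ and $s\in[0,1]$, let $S$ contain each point of $X$ independently with probability $s$. Let $\phi_{X,r,s}$ be the average over $S$ of $\phi[\,\cdot\mid\La_r(x)\text{ is open for all }x\in S]$. For $r=1$, replace $\La_1(x)$ by the edge $e_0+x$.

We say that $\mathsf D(r,s)$ holds if $\mu[f]\ge\phi_{X,r,s}[f]$ for every such $X$ and every increasing $f$ depending on finitely many edges outside the strip $\mathbb R\times[-8r,8r]$.

\begin{proposition}\label{prop:amplify}
For every $\eta>0$, there exist $s_0,C>0$ such that $\mathsf D(r,s_0)$ holds for all $\eps>0$ and $r\ge C\eps^{-2-\eta}$.
\end{proposition}

\begin{proof}
We may assume that $p<1$. The measure $\mu$ dominates the tilt of $\phi$ by $\prod_{x\in X}(1+y\,\omega_{e_0+x})$, for some $y\ge c\eps$. Expanding the product writes this tilt as a mixture of the measures $\phi[\,\cdot\mid e_0+x\text{ is open for }x\in S]$. An edge is open with conditional probability at least $1/3$ under $\phi$. Hence the conditional odds that a given $x$ belongs to $S$ are at least $y/3$. This proves $\mathsf D(1,c\eps)$.

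We next show that, for $R/r$ large and $s\le r/R$,
\begin{equation}\label{eq:step}
\mathsf D(r,s)\ \Longrightarrow\ \mathsf D\big(R,\;c\,s\,\tfrac Rr\,\Delta(r,R)\big).
\end{equation}
Let $f$ be increasing and depend on edges outside $\mathbb R\times[-8R,8R]$. In each large box $\La_R(x')$ under consideration, select $n=\lfloor R/16r\rfloor$ small boxes centred on $16r\Z$. Discard all other small boxes, which is allowed by monotonicity. We replace the small boxes by the large one, for one $x'$ at a time.

Take $x'=0$, and fix the set $O$ of edges conditioned to be open in the other large boxes. Write $\phi_O=\phi[\,\cdot\mid O\text{ is open}]$ and $F(B)=\phi_O[f\mid B\text{ is open}]-\phi_O[f]\ge0$. For a small box $B$ centred at $x$, monotonicity gives
\[
F(B)\ge\phi_O[f\mid H_r(x)]-\phi_O[f]\ge\Cov_{\phi_O}(f,\mathbf 1_{H_r(x)}).
\]
Conditioning on the innermost open circuit in $\Ann(R,2R)$ gives
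\[
F(\La_R)\le\phi_O[f\mid A_R]-\phi_O[f]\le C\Cov_{\phi_O}(f,\mathbf 1_{A_R}).
\]
By Proposition~\ref{prop:boost}, the conditional expectation of $\mathbf 1_{H_r(x)}-c\Delta(r,R)\mathbf 1_{A_R}$ given the outside of $\La_{8R}$ is increasing. The FKG inequality therefore yields $F(B)\ge c\Delta(r,R)F(\La_R)$.

With probability $ns(1-s)^{n-1}\ge ns/2$, exactly one small box is chosen to be open. The other outcomes do not decrease the expectation of $f$. The small boxes thus increase it by at least $c\,ns\,\Delta(r,R)F(\La_R)$, and \eqref{eq:step} follows.

Fix $\eta'>0$. By \eqref{eq:exponents}, there is $M$ such that the factor multiplying $s$ in \eqref{eq:step} exceeds $(R/r)^{1/2-\eta'}$ whenever $R/r\ge M$. Set $s_0=M^{-2}$. Iterating with $R=Mr$ gives $\mathsf D(M^k,s_0)$ as soon as $c\eps M^{k(1/2-\eta')}\ge s_0$. A last step with $R/r\in[M,M^2]$ reaches every larger scale. It remains to take $\eta'$ small.
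\end{proof}

\section{A solvable tilt of the critical measure}\label{sec:tilt}

\subsection{The tilted measure}
Fix $z\in(0,1/4]$ and let $I=[-1,1]$. For $g>0$, a large odd integer $m$ and an integer $r$, set
\[
x_j=-1+\frac{2j-1}m\quad(1\le j\le m),\qquad \delta=\frac1{8mr},\qquad t=\frac{2g}m .
\]
Let $Q_j=\La_{1/8m}(x_j)$. In lattice units, these are boxes of radius $r$ centred on $16r\Z$. Define $a$ by $z(e^{-1/4}a)^{1/2}=t$, so that $a$ is of order $m^{-2}$ for fixed $g$. Let $\rho_j$ be the uniform probability density on the disc of radius $a$ centred at $x_j$.

Call a loop \emph{inner} if it lies in the interior of some $Q_j$. The other loops meet $Q_j$ along arcs with endpoints on $\partial Q_j$. Say that $j$ is \emph{bad} if two such arcs meet the support of $\rho_j$, and \emph{good} otherwise.

Set $T_j=0$ if $j$ is bad. If $j$ is good, let $T_j$ be the conditional expectation of $\cos\pi h(\rho_j)$ given $\omega$ and the signs of the non-inner loops. In that case,
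\[
h(\rho_j)=k+\xi b+\sum_{\ell\text{ inner}}\xi_\ell\,\rho_j(\itr\ell).
\]
Here $k$ is an integer whose parity can be read in $Q_j$, $\xi$ is a sign, and $b$ is the mass of $\rho_j$ on one side of the arc, if there is one. Consequently $T_j=(-1)^k\cos(\pi b)\prod_{\ell\text{ inner}}\cos\pi\rho_j(\itr\ell)$ depends only on the edges of $Q_j$.

Let $\nu$ be the probability measure with density proportional to
\[
W=\prod_{j=1}^m(1+2zT_j)
\]
with respect to $\phi_\delta$. The signs remain independent and uniform under $\nu$.

\begin{lemma}\label{lem:dom}
In lattice units, $\nu$ is stochastically dominated by $\phi_{X,r,4z}$, where $X$ is the set of centres of the $Q_j$.
\end{lemma}

\begin{proof}
Write $1+2zT_j=(1-2z)+2z(1+T_j)$ and expand. This expresses $\nu$ as a mixture, over sets $S$, of the tilts of $\phi_\delta$ by $\prod_{j\in S}(1+T_j)$. Each such tilt is a mixture of conditionings on the configuration in $\bigcup_{j\in S}Q_j$. It is therefore dominated by the conditioning on these boxes being open. Since $0\le1+T_j\le2$, the conditional probability that $j\in S$, given the rest of $S$, is at most $4z$.
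\end{proof}

Let $G$ be the Dirichlet Green function of $\C\setminus I$, normalised so that $G(x,y)\sim-\log|x-y|$. The main result of this section is that $\nu$ pins $h$ to an even constant on $I$.

\begin{proposition}\label{prop:pin}
For every smooth $f$ with compact support in $\C\setminus I$ and $\int f\in\Z$,
\[
\lim_{g\to\infty}\limsup_{m\to\infty}\limsup_{r\to\infty}\Big|\nu\big[e^{i\pi h(f)}\big]-e^{-G(f,f)/2}\Big|=0 .
\]
\end{proposition}

We first reduce the statement to a computation on a Coulomb gas, then carry out this computation.

\subsection{From loops to a Coulomb gas}
Let $\E^*$ be the expectation under the law of $\Phi$ tilted by $\prod_j(1+2z\cos\Phi(\rho_j))$.

\begin{lemma}\label{lem:local}
For $f$ as above and fixed $g$, $\displaystyle\lim_{m\to\infty}\limsup_{r\to\infty}\big|\nu[e^{i\pi h(f)}]-\E^*[e^{i\Phi(f)}]\big|=0$.
\end{lemma}

\begin{proof}
Let $W^*=\prod_j(1+2z\cos\pi h(\rho_j))$. Let $Y$ be $1$ or $e^{i\pi h(f)}$; for $m$ large, it does not depend on the signs of inner loops. Average $W^*$ over these signs. The result equals $W$ if no index is bad, and lies in $[0,2^{|S|}W]$ if $S$ is the set of bad indices.

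Let $\varpi$ be the maximum over boundary conditions on $Q_j$ of the critical probability that $j$ is bad. Under $\nu$, given the outside of $Q_j$, this event has probability at most $3\varpi$. Summing over $S\neq\emptyset$,
\[
\big|\phi_\delta[W^*Y]-\phi_\delta[WY]\big|\le2\big((1+6\varpi)^m-1\big)\,\phi_\delta[W].
\]
By Lemma~\ref{lem:four}, $\limsup_r\varpi\le C(am)^2=O(m^{-2})$, so the prefactor tends to $0$. Finally, $W^*Y$ is a finite linear combination of exponentials, and Proposition~\ref{prop:M} gives the limit of $\phi_\delta[W^*Y]$ as $r\to\infty$.
\end{proof}

For $\mathbf q\in\{-1,0,1\}^m$, set
\[
w(\mathbf q)=t^{\sum_j|q_j|}\prod_{i<j}(x_j-x_i)^{q_iq_j},\qquad Z_k=\sum_{\mathbf q:\,\sum q_j=k}w(\mathbf q).
\]
For a function $V$ on $I$, set $\mathsf S(V)=Z_0^{-1}\sum_{\sum q_j=0}w(\mathbf q)\big(\sum_jq_jV(x_j)\big)^2$. Write $U_f(x)=\int\log|x-y|f(y)dy$.

Note that $\cE(\rho_j)=\frac14-\log a$, and that $U_f$ is harmonic near $I$. Expanding the tilt and using the mean value property gives two identities. If $\int f=0$, then
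\begin{equation}\label{eq:var}
\E^*[\Phi(f)^2]=\cE(f)-\mathsf S(U_f).
\end{equation}
If $f_*$ is a smooth radial probability density supported in $\{|x|>2\}$, then $U_{f_*}$ equals a constant $U_*$ near $I$, and
\begin{equation}\label{eq:charged}
\E^*[e^{i\Phi(f_*)}]=e^{-\cE(f_*)/2-U_*}\,Z_{-1}/Z_0 .
\end{equation}

Let $\mathsf T_k$ be the Chebyshev polynomials of the first kind.

\begin{lemma}\label{lem:gas}
Let $V=\sum_{k\ge0}v_k\mathsf T_k$ be real-analytic near $I$. Then
\[
\lim_{g\to\infty}\lim_{m\to\infty}\mathsf S(V)=\sum_{k\ge1}\tfrac k2v_k^2,\qquad
\lim_{g\to\infty}\lim_{m\to\infty}\frac{Z_{-1}}{Z_0}=\frac1{\sqrt2}.
\]
\end{lemma}

We will use the following classical facts from potential theory. The operator $\cL u(x)=-\int_I\log|x-y|\,u(y)dy$ is positive on $L^2(I)$. It maps $\frac1\pi(1-x^2)^{-1/2}$ to the constant $\log2$, and $\frac k\pi\mathsf T_k(x)(1-x^2)^{-1/2}$ to $\mathsf T_k$ for $k\ge1$. In particular, $\langle\mathsf T_k,\cL^{-1}\mathsf T_k\rangle=k/2$ and $\langle1,\cL^{-1}1\rangle=1/\log2$.

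\begin{proof}[Proof of Proposition~\ref{prop:pin}]
Let $I_m$ be the closed $a$-neighbourhood of $I$, and $G_m$ the Green function of its complement. By the Markov property, $\Phi=\Phi_m+\Psi$, where $\Phi_m$ is a Dirichlet GFF outside $I_m$ independent of $\Psi$. The tilt depends only on $\Psi$, so the same holds under $\E^*$. Also, $G_m(f,f)\to G(f,f)$. By Lemma~\ref{lem:local}, it suffices to show that $e^{i\Psi(f)}\to1$ in probability under $\E^*$, as $m\to\infty$ and then $g\to\infty$.

If $\int f=0$, then $\cE(f)-G(f,f)$ is the energy of the balayage of $f$ onto $I$. This energy equals $\sum_k\frac k2v_k^2$, where $U_f=\sum_k v_k\mathsf T_k$ on $I$. Hence \eqref{eq:var} and Lemma~\ref{lem:gas} give $\E^*[\Psi(f)^2]\to0$.

The balayage of $f_*$ is the equilibrium measure of $I$, so $G(f_*,f_*)=\cE(f_*)+2U_*+\log2$. Hence \eqref{eq:charged} and Lemma~\ref{lem:gas} give $\E^*[e^{i\Psi(f_*)}]\to1$. A general $f$ is a function of zero mean plus an integer multiple of $f_*$.
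\end{proof}

\subsection{Proof of Lemma~\ref{lem:gas}}

\emph{Step 1: Pfaffian formulas.} Define antisymmetric matrices with zero diagonal by $\mathsf J_{ij}=\operatorname{sgn}(j-i)$ and $\mathsf B_{ij}=2t^2/(x_j-x_i)$. If $\mathbf q$ has support $S$ of even size, Cauchy's determinant formula reads
\[
\mathbf 1_{\{\sum q_j=0\}}\,w(\mathbf q)=\Pf\Big(\tfrac{1-q_iq_j}4\,\mathsf B_{ij}\Big)_{i,j\in S}.
\]
Expand the Pfaffian over pairings and sum over the signs $(q_j)_{j\in S}$. The result is $\Pf\mathsf B_S$. If a factor $q_iq_j$ is inserted, only the pairings matching $i$ with $j$ survive, and they change sign. Therefore
\[
Z_0=\sum_{|S|\text{ even}}\Pf\mathsf B_S,\qquad
\sum_{\sum q_k=0}q_iq_j\,w(\mathbf q)=-\mathsf B_{ij}\frac{\partial Z_0}{\partial\mathsf B_{ij}}\quad(i<j).
\]
Since $\Pf\mathsf J_S=1$, the minor summation formula \cite{Ste} gives $Z_0^2=\det(1-\mathsf{JB})$ for every antisymmetric $\mathsf B$. Hence $\partial\log Z_0/\partial\mathsf B_{ij}=\mathsf\Gamma_{ij}$, where $\mathsf\Gamma=(1-\mathsf{JB})^{-1}\mathsf J$. Using neutrality, we obtain
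\begin{equation}\label{eq:Sdisc}
\mathsf S(V)=t^2\sum_{i,j}\mathsf\Gamma_{ij}\,P(x_i,x_j),\qquad P(x,y):=\frac{(V(x)-V(y))^2}{y-x}.
\end{equation}

Now add a charged point $x_{m+1}$ and let it tend to $+\infty$. The identity above shows that $Z_{-1}$ is the sum over odd $S$ of the Pfaffians of $\mathsf B_S$ bordered by a last column with entries $t$. This sum is $t\sum_j\partial Z_0/\partial\mathsf B_{j,m+1}$ for the system with $m+1$ points, evaluated at $\mathsf B_{\cdot,m+1}=0$. Thus
\begin{equation}\label{eq:Zdisc}
Z_{-1}/Z_0=t\sum_j\big((1-\mathsf{JB})^{-1}\mathbf 1\big)_j .
\end{equation}

\smallskip\noindent\emph{Step 2: the limiting operator.} Set $\lambda=g^2$. On $L^2(I)$, define
\[
Ju(x)=\int_x^1u-\int_{-1}^xu,\qquad Au(x)=\text{p.v.}\!\int_I\frac{2u(y)}{y-x}dy=2(\cL u)'(x).
\]
The operator $J$ is Hilbert--Schmidt and $A$ is bounded. Both exchange even and odd functions. Integration gives
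\begin{equation}\label{eq:JA}
(1-\lambda JA)u=u+4\lambda\cL u-2\lambda\big(\cL u(1)+\cL u(-1)\big).
\end{equation}
On odd functions, this operator is $1+4\lambda\cL$, which is invertible.

Suppose that $u$ is even and that $(1-\lambda JA)u$ is a constant $v$. Then $u'=-2\lambda Au\in L^2$. Moreover $u(\pm1)=v$, since $Jf(1)+Jf(-1)=0$ for all $f$. Antisymmetrising the kernel gives $\int xu\,Au=-(\int u)^2$. Multiplying the equation for $u'$ by $xu$ and integrating, we find
\begin{equation}\label{eq:poho}
v^2=\tfrac12\int u^2+2\lambda\Big(\int u\Big)^2 .
\end{equation}
Taking $v=0$ shows that $1-\lambda JA$ is injective. As $JA$ is compact, it is invertible.

\smallskip\noindent\emph{Step 3: the limit $m\to\infty$.} Identify vectors with step functions on the $m$ intervals of length $2/m$ centred at the $x_j$. Then $\mathsf{JB}$ becomes $\lambda J_mA_m$, where $J_m$ and $A_m$ have step kernels $\operatorname{sgn}(j-i)$ and $2/(x_j-x_i)$, both vanishing for $i=j$. Clearly $J_m\to J$ in Hilbert--Schmidt norm. By Hilbert's inequality, $\|A_m\|\le2\pi$. Testing against Lipschitz functions and antisymmetrising shows that $A_m\to A$ weakly.

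Suppose that $(u_m)$ is bounded and $(1-\lambda J_mA_m)u_m\to v$. Then $(u_m)$ is precompact because $J$ is compact, and every limit point solves $(1-\lambda JA)u=v$. It follows that the inverses of $1-\lambda J_mA_m$ are uniformly bounded and converge strongly. Consequently, the step kernel $\mathsf\Gamma_{ij}$ converges in $L^2(I^2)$ to the antisymmetric kernel of $\Gamma=(1-\lambda JA)^{-1}J$. By \eqref{eq:Sdisc} and \eqref{eq:Zdisc},
\[
\mathsf S(V)\to\lambda\iint\Gamma(x,y)P(x,y)\,dx\,dy,\qquad \frac{Z_{-1}}{Z_0}\to g\int u_\lambda,\quad\text{where }u_\lambda=(1-\lambda JA)^{-1}1 .
\]

\smallskip\noindent\emph{Step 4: the limit $g\to\infty$.} By \eqref{eq:JA}, $u_\lambda$ is a multiple of $(1+4\lambda\cL)^{-1}1$. Let $\varsigma$ be the spectral measure of $\cL$ at the vector $1$, so that $\int s^{-1}d\varsigma(s)=1/\log2$. By dominated convergence,
\[
\frac{\int u_\lambda^2}{\lambda(\int u_\lambda)^2}
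=\frac{\int\lambda(1+4\lambda s)^{-2}d\varsigma(s)}{\big(\int\lambda(1+4\lambda s)^{-1}d\varsigma(s)\big)^2}\longrightarrow0 .
\]
Equation \eqref{eq:poho} with $v=1$ then gives $\lambda(\int u_\lambda)^2\to1/2$. Since $Z_{-1}\ge0$, the second claim follows.

For the first claim, let $f$ and $F$ be odd polynomials. As $JF'=-2F$,
\begin{equation}\label{eq:res}
\lambda\langle f,\Gamma F'\rangle=-2\lambda\langle f,(1+4\lambda\cL)^{-1}F\rangle\longrightarrow-\tfrac12\langle f,\cL^{-1}F\rangle .
\end{equation}
The left-hand side is bounded in absolute value by $\langle f,\cL^{-1}f\rangle^{1/2}\langle F,\cL^{-1}F\rangle^{1/2}$. Introduce the kernel
\[
\Gamma_\infty(x,y)=\frac{1-xy}{2\pi^2(y-x)\sqrt{1-x^2}\sqrt{1-y^2}} .
\]
Write $1-xy=(1-y^2)+y(y-x)$, and recall that $\text{p.v.}\!\int_I\frac{\sqrt{1-y^2}\,\mathsf T_k'(y)}{y-x}dy=-\pi k\mathsf T_k(x)$. For odd $k$, this gives $\Gamma_\infty\mathsf T_k'=-\frac12\cL^{-1}\mathsf T_k$. The limit in \eqref{eq:res} is therefore $\langle f,\Gamma_\infty F'\rangle$.

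Both kernels are antisymmetric, and both pair functions of equal parity to zero. Moreover, $P$ is antisymmetric and analytic, so its Chebyshev coefficients decay geometrically. Dominated convergence yields $\lambda\iint\Gamma P\to\iint\Gamma_\infty P$. With $x=\cos\theta$ and $y=\cos\theta'$,
\[
\iint\Gamma_\infty P=\frac1{16\pi^2}\iint_{[-\pi,\pi]^2}\frac{(V(\cos\theta)-V(\cos\theta'))^2}{\sin^2\frac{\theta-\theta'}2}\,d\theta\,d\theta'=\sum_{k\ge1}\tfrac k2v_k^2,
\]
by Douglas' formula for the Dirichlet integral. \qed

\section{Dual arms near the line}\label{sec:arms}

Let $\Arm(d,L)$ be the event that a dual path in the half-plane $\{y\ge d\}$ joins $[-8d,8d]\times[d,8d]$ to $\partial\La_{Ld}$.

\begin{proposition}\label{prop:arm}
There exists an absolute constant $C_0$ with the following property. For all $L\ge32$ and $\eta>0$, there exists $C$ such that
\[
\mu[\Arm(d,L)]\le C_0/L\qquad\text{for all }\eps>0\text{ and }d\ge C\eps^{-2-\eta}.
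\]
\end{proposition}

The proof rests on the following consequence of Proposition~\ref{prop:pin}. Let $B,B'$ be squares in the upper half-plane, and assume that the doubled squares $2B$ and $2B'$ are disjoint and at positive distance from the real axis. Let $\rho,\rho'$ be smooth probability densities supported in $B,B'$. Let $E$ be the event that dual circuits surround $B$ in $2B$ and $B'$ in $2B'$, and belong to the same dual cluster.

\begin{lemma}\label{lem:conn}
$\displaystyle\limsup_{g\to\infty}\limsup_{m\to\infty}\limsup_{r\to\infty}\nu[E]\le\pi^{-2}G(\rho,\rho')$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a smooth probability density supported just above $I$ and below $2B\cup2B'$. By spreading $\sigma$ along $I$ at small height, we can make $G(\sigma,\sigma)$ arbitrarily small. Below, $o(1)$ refers to the limit in the statement, followed by $G(\sigma,\sigma)\to0$.

For a loop $\ell$, let $m_\ell=\sigma(\itr\ell)$, and let $\hat m_\ell\in\{0,1\}$ be a nearest integer. Then
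\[
H=h(\sigma)-\sum_\ell\xi_\ell(m_\ell-\hat m_\ell)
\]
is an integer whose parity is determined by $\omega$, and
\[
\nu[\cos\pi h(\sigma)\mid\omega]=(-1)^H\prod_\ell\cos\pi(m_\ell-\hat m_\ell).
\]
By Proposition~\ref{prop:pin}, the expectation of this quantity is $1-o(1)$. So $H$ is even with probability $1-o(1)$, and $\sum_\ell(m_\ell-\hat m_\ell)^2\to0$ in probability. In particular, $h(\sigma)-H\to0$ in probability.

Set $\alpha_\ell=|\rho(\itr\ell)-\hat m_\ell|$ and $\alpha'_\ell=|\rho'(\itr\ell)-\hat m_\ell|$. Then $h(\rho)-H=\sum_\ell(-1)^{\hat m_\ell}\xi_\ell\alpha_\ell$, and similarly for $\rho'$. Fix $s\in(0,\pi/4)$ and let $\Pi_\pm=\prod_\ell\cos s(\alpha_\ell\pm\alpha'_\ell)$, so that $0\le\Pi_+\le\Pi_-\le1$. These are the conditional expectations of $e^{is(h(\rho)+h(\rho')-2H)}$ and $e^{is(h(\rho)-h(\rho'))}$ given $\omega$. Proposition~\ref{prop:pin} therefore gives
\begin{equation}\label{eq:Pi}
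\nu[\Pi_\pm]=\exp\Big(-\frac{s^2}{2\pi^2}G(\rho\pm\rho',\rho\pm\rho')\Big)+o(1).
\end{equation}

Suppose that $E$ occurs and that $H$ is even. The height of the dual cluster $\mathcal C$ containing the circuits is odd, and it equals $H+\sum_\ell\xi_\ell(\mathbf 1_{\{\mathcal C\subset\itr\ell\}}-\hat m_\ell)$. Hence some loop satisfies $\mathbf 1_{\{\mathcal C\subset\itr\ell\}}\ne\hat m_\ell$. This loop cannot lie inside one of the two circuits, since both terms would then vanish. Thus $\alpha_\ell=\alpha'_\ell=1$, and $\Pi_+\le\cos(2s)\Pi_-$. We conclude that
\[
\nu[E]\le\frac{\nu[\Pi_--\Pi_+]}{1-\cos2s}+\nu[1-\Pi_-]+o(1).
\]
Insert \eqref{eq:Pi} and let $s\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:arm}]
Let $s_0$ be given by Proposition~\ref{prop:amplify}, and set $z=s_0/4$ and $d_0=1/(8L)$. For parameters $g,m$ to be chosen, take $r=\lceil d/(8md_0)\rceil$. Then $\delta d\to d_0$ as $d\to\infty$.

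Work on $\delta\Z^2$. Cover neighbourhoods of $[-8d_0,8d_0]\times[d_0,8d_0]$ and of $\partial\La_{Ld_0}\cap\{y\ge d_0\}$ by squares $B$ and $B'$ respectively. Take the side of each square to be $1/8$ of the height of its centre. This requires boundedly many squares $B$, and boundedly many squares $B'$ at each dyadic height.

If $\Arm(d,L)$ occurs, some $B$ is joined to some $B'$ by a dual path in $\La_1\cap\{y\ge d_0/2\}$. The doubled squares are away from the defect. By FKG and RSW under $\mu$, adding dual circuits around $B$ and $B'$ costs only a constant factor.

The resulting event is decreasing and contained in $E$. For $m$ large, it depends only on edges outside the strip of half-width $8r\delta=1/m$. By Proposition~\ref{prop:amplify} and Lemma~\ref{lem:dom}, its $\mu$-probability is at most $\nu[E]$ as soon as $r\ge C\eps^{-2-\eta}$. By Lemma~\ref{lem:conn}, we may fix $g$ and $m$ so that $\nu[E]\le G(\rho,\rho')$ for $r$ large and for all of the finitely many pairs $(B,B')$.

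For $x,x'$ in the upper half of the disc of radius $1/2$, we have $G(x,x')\le C\operatorname{Im}x\operatorname{Im}x'/|x-x'|^2$. Summing over the dyadic heights $y'\le Ld_0$ of $B'$ gives
\[
\mu[\Arm(d,L)]\le C\sum_{y'}\frac{d_0y'}{(Ld_0)^2}\le\frac{C_0}L.\qedhere
\]
\end{proof}

We draw two consequences. The first concerns the homogeneous model. Define
\[
\pi^+(r,R)=\phi^0_{\Ann(r,R)}\big[\text{a dual path crosses }\Ann(r,R)\ \big|\ \Ann(r,R)\cap\{y\le-r/2\}\text{ is open}\big].
\]

\begin{corollary}\label{cor:half}
For every $\eta>0$, there exists $C$ such that $\pi^+(r,R)\le C(r/R)^{1-\eta/2}$ for all $1\le r\le R$.
\end{corollary}

\begin{proof}
Consider $\pi^+(r,Lr)$, and retain only the crossing of $\Ann(2r,Lr/2)$. Argue as in Lemma~\ref{lem:barrier}, with one open circuit on each side. Up to a constant factor, we may then replace the free boundary condition by the wired one. The resulting measure dominates the translate of $\mu_1$ whose defect lies on $\{y=-r\}$. Proposition~\ref{prop:arm} with $d=r/2$ gives $\pi^+(r,Lr)\le C/L$ for $r$ large in terms of $L$.

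Free boundary conditions favour dual crossings, as does conditioning fewer edges to be open. Hence $\pi^+(r,L^kr)\le\prod_{i<k}\pi^+(L^ir,L^{i+1}r)$. Choose $L$ large.
\end{proof}

The second consequence is a finite-size criterion. Let $u(R,K)$ be the $\mu$-probability of a dual top--bottom crossing of $[-KR,KR]\times[-R,R]$. A union bound with Proposition~\ref{prop:arm} gives only $u(R,K)\le CK$. To do better, we show that a dual cluster which approaches the line once must do so many times.

\begin{corollary}\label{cor:seed}
For all $K\ge1$ and $\theta,\eta>0$, there exists $C$ such that for every $\eps>0$, some $R\le C\eps^{-2-\eta}$ satisfies $u(R,K)\le\theta$.
\end{corollary}

\begin{proof}
Set $K'=2K$ and $\rho_i=(100K')^id$ for $1\le i\le J+1$, with $J$ to be chosen. Take $d=C\eps^{-2-\eta}$, with $C$ so large that Proposition~\ref{prop:arm} applies to $L=\rho_{J+1}/d$.

Let $V_i$ be the event that $[0,K'\rho_i]\times[d,\rho_i]$ has a dual top--bottom crossing. Then $u(\rho_i,K)\le\mu[V_i]$. Assume, for a contradiction, that $\mu[V_i]>\theta$ for every $i$.

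For $x\in d\Z$ and $i\le J$, say that there is an \emph{arch} around $x$ at scale $i$ if the following three events occur:
\begin{itemize}
\item the translate of $V_i$ by $x+\rho_i$;
\item the translate of $V_i$ by $x-(K'+1)\rho_i$;
\item a dual horizontal crossing of $x+[-(K'+1)\rho_i,(K'+1)\rho_i]\times[\rho_i/2,\rho_i]$.
\end{itemize}
Condition on the configuration outside $x+\Ann(\rho_i/4,(K'+2)\rho_i)$. By Lemma~\ref{lem:barrier}, RSW and FKG, an arch occurs with conditional probability at least $c\theta^2$, where $c=c(K)$. These annuli are disjoint. The number $N_x$ of scales with an arch around $x$ therefore dominates a binomial variable $\mathrm{Bin}(J,c\theta^2)$.

Write $\rho=\rho_{J+1}$. Let $F_x$ be the event that a dual path in $\{y\ge d\}$ joins $[x,x+d]\times\{d\}$ to height $\rho$. Let $\mathcal N$ be the number of $x\in d\Z\cap[-2\rho,(K'+2)\rho]$ for which $F_x$ occurs. Proposition~\ref{prop:arm} gives $\mu[F_x]\le C_0d/\rho$, so $\mu[\mathcal N]\le CK$.

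On $V_{J+1}$, the event $F_x$ occurs for some $x\in[0,K'\rho]$. The corresponding path meets every arch around $x$, so $\mathcal N\ge N_x$. Since $F_x$ is decreasing and $\{N_x<k\}$ is increasing, FKG gives
\[
\mu[V_{J+1}]\le\mu[\mathcal N\ge k]+\sum_x\mu[F_x]\,\mu[N_x<k]\le CK\Big(\frac1k+\mathbb P\big[\mathrm{Bin}(J,c\theta^2)<k\big]\Big).
\]
Choosing $k$ and then $J$ large makes the right-hand side smaller than $\theta$, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

It remains to show that a line which is rarely crossed at one scale is crossed even more rarely at larger scales. The reason is that one weak spot is of no use without a dual arm on each side of it. We state the estimate, deduce the theorems, and then prove it.

\begin{lemma}\label{lem:rec}
There exist $c,C>0$ such that the following holds for $K,K'\ge1$, $M\ge12K$ and $u=u(R,K)$. First, for $\ell\ge KR$,
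\begin{equation}\label{eq:union}
\mu\big[[-\ell,\ell]\times[-R,R]\text{ has a dual top--bottom crossing}\big]\le C\tfrac\ell R\big(u+e^{-cK}\big).
\end{equation}
Second,
\begin{equation}\label{eq:rec}
u(MR,K')\le CK'M\Big(u\,\pi^+(6KR,MR)^2+K'Mu^2+e^{-cK}\Big).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:perco} and~\ref{thm:cut}]
Fix $\eta\in(0,1/10)$ and set $\beta=1-3\eta$. For a large $n_0$ depending only on $\eta$, define
\[
M_k=\lceil n_k^\eta\rceil,\qquad K_k=\lceil\log^2n_k\rceil,\qquad n_{k+1}=M_kn_k,\qquad R_{k+1}=M_kR_k .
\]
By Corollary~\ref{cor:seed}, we may choose $R_0\le C\eps^{-2-\eta}$ with $u(R_0,K_0)\le n_0^{-\beta}$.

We claim that $u(R_k,K_k)\le n_k^{-\beta}$ for all $k$. Assume this for $k$, and drop the index. By Corollary~\ref{cor:half}, the three terms of \eqref{eq:rec} are at most $C\log^6n$ times
\[
n^{-\beta}M^{-1+\eta},\qquad n^{-2\beta}M^2,\qquad Me^{-c\log^2n},
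\]
respectively. For $n_0$ large, each of the three terms is at most $\frac13(nM)^{-\beta}$. This proves the claim.

Let $R_k\le R<R_{k+1}$. A dual top--bottom crossing of $\La_R$ contains one of $[-R_{k+1},R_{k+1}]\times[-R_k,R_k]$. By \eqref{eq:union}, its probability is at most $Cn_k^{-1+4\eta}\le C(R/R_0)^{-1+5\eta}$. As $\eta$ is arbitrary, Theorem~\ref{thm:cut} follows for $p>p_c$.

For $p<p_c$, the measure $\mu_p$ is dominated by the wired limit. The dual of the latter is the free limit of a model of the same type, with defect weight larger than $p_c$. This gives the second statement of Theorem~\ref{thm:cut}.

For Theorem~\ref{thm:perco}, consider for each $k\ge0$ the following two events:
\begin{itemize}
\item an open horizontal crossing of $[0,K_{k+1}R_{k+1}]\times[-R_k,R_k]$;
\item an open vertical crossing of $[0,K_{k+1}R_{k+1}]\times[-R_{k+1},R_{k+1}]$.
\end{itemize}
The first fails with probability at most $n_k^{-1/2}$, by \eqref{eq:union}. The second fails with probability at most $Ce^{-cK_{k+1}}$, by RSW. For $n_0$ large, all these events occur with probability at least $1/2$.

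The $k$th vertical crossing meets the $k$th and $(k+1)$st horizontal crossings. Hence $\mu[\La_{R_0}\leftrightarrow\infty]\ge1/2$. By FKG, RSW and \eqref{eq:exponents},
\[
\mu[0\leftrightarrow\infty]\ge\mu[\La_{R_0}\leftrightarrow\infty]\;\phi[A_{R_0}]\;\phi[0\leftrightarrow\partial\La_{2R_0}]\ge c\,\eps^{(2+\eta)(1/8+\eta)},
\]
with $c=c(\eta)>0$. This proves Theorem~\ref{thm:perco}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rec}]
Call $x\in\frac{KR}2\Z$ \emph{weak} if $[x-KR,x+KR]\times[-R,R]$ has a dual top--bottom crossing. Call a dual path in the strip $\{|y|\le R\}$ \emph{long} if its horizontal extent is at least $KR/2$.

By RSW, a portion of the strip of length $\ell$ contains a long path with probability at most $C\frac\ell Re^{-cK}$. A top--bottom crossing of the strip that is not long lies in the rectangle of a weak point. This proves \eqref{eq:union}.

For \eqref{eq:rec}, consider the portion of the strip with abscissa in $[-(K'+2)MR,(K'+2)MR]$. A long path exists there with probability at most $CK'Me^{-cK}$. By Lemma~\ref{lem:barrier}, two given points at distance larger than $4KR$ are both weak with probability at most $Cu^2$. These two possibilities account for the last two terms of \eqref{eq:rec}.

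Suppose that neither occurs, and that a dual path $\gamma^*$ crosses $[-K'MR,K'MR]\times[-MR,MR]$ from top to bottom. It crosses the strip at some weak point $x$. Every dual top--bottom crossing of the portion considered then lies in $\La_{5KR}(x)$.

Set $r=6KR$ and $\mathcal A=x+\Ann(r,MR)$. The strip meets $\mathcal A$ in two rectangles, and each of them has an open horizontal crossing. Any choice of two such crossings splits $\mathcal A$ into an upper and a lower part.

Follow $\gamma^*$ from the top until it first hits $\La_r(x)$. This piece stays in $\{y>-R\}$, and it contains a crossing of $\mathcal A$. That crossing cannot lie in the lower part, for it would then be a long path. So the upper part is crossed by a dual path. By symmetry, so is the lower part.

Explore the lowest open crossings of the two rectangles, and condition on all edges outside the upper part that they define. This determines whether $x$ is weak and whether the lower part is crossed. In the upper part, each of the two open crossings is wired. Wiring them to each other changes probabilities by a factor at most $4$. After this change, the measure dominates the one defining $\pi^+(r,MR)$. The upper part is therefore crossed by a dual path with conditional probability at most $4\pi^+(r,MR)$.

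A dual crossing below the lowest open crossings also lies below the highest ones. We may thus repeat the argument with the highest crossings, and gain a second factor $4\pi^+(r,MR)$. Finally, $x$ is weak with probability $u$. Summing over the at most $CK'M$ values of $x$ gives the first term of \eqref{eq:rec}.
\end{proof}

\end{document}
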